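# Polynomial-Size $(1+\varepsilon)$ Flow Sparsifiers for Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *flow sparsifier* of a capacitated graph with $k$ terminals is a small graph that routes the same multicommodity demands between the terminals, up to a factor called its *quality*. In general, quality $1$ cannot be reached with size bounded in $k$ [Krauthgamer and Mosenzon, SODA 2023], and contractions cannot reach even quality $1+\varepsilon$ [Chen and Tan, SODA 2024]. Quality $1+\varepsilon$ at polynomial size has been known only for very restricted graphs, such as quasi-bipartite and series-parallel graphs.

We prove that every planar graph, and more generally every graph excluding a fixed minor, has a flow sparsifier of quality $1+\varepsilon$ and size $f(\varepsilon)\cdot k^3\log^4 k$. The capacities and the placement of the terminals are arbitrary. The result follows from a reduction theorem: in minor-free graphs, sparsifying $k$ terminals reduces to sparsifying $O(\varepsilon^{-3})$ terminals, at a loss of $1+\varepsilon$ in quality. The main tool is a separator theorem in which the cut edges are rerouted through a few portals at small average cost. We also obtain $(1+\varepsilon)$ cut sparsifiers of size $f(\varepsilon)\cdot k^2\log^4k$ for all minor-free graphs.

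## 1 Introduction

Vertex sparsification asks how much of a large network must be kept when only a few of its vertices matter. The input is an undirected graph $G$ with edge capacities and a set $K$ of $k$ terminals. A *cut sparsifier* of quality $q$ preserves, up to a factor $q$, the minimum cut for every bipartition of $K$. A *flow sparsifier* meets the stronger requirement of preserving every multicommodity flow between terminals. The central problem is how close to $1$ the quality can be when the size is polynomial in $k$.

Moitra [Moi09] and Leighton and Moitra [LM10] obtained quality $O(\log k/\log\log k)$ using the terminals alone; see also [CLLM10, EGK+14, MM10]. For graphs excluding a fixed minor, the same approach gives constant quality [CKR04, EGK+14]. Chuzhoy [Chu12] obtained constant quality in general graphs, with size depending on the capacity incident to the terminals.

Much less is known when the quality must be close to $1$. Exact cut sparsifiers of size $2^{2^k}$ always exist [HKNR98], and for planar graphs the optimal size is $2^{\Theta(k)}$ [KR13, KPZ19]. Exact flow sparsifiers need unbounded size already for six terminals [KM23]. So do $(1+\varepsilon)$ flow sparsifiers obtained by contraction, for a small constant $\varepsilon$ [CT24a]. Further limits of contraction appear in [CTY26].

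The positive results for flows concern narrow classes. Andoni, Gupta and Krauthgamer [AGK14], who initiated the study of $(1+\varepsilon)$ flow sparsifiers, obtained size $\mathrm{poly}(k/\varepsilon)$ for quasi-bipartite graphs and exact sparsifiers for series-parallel graphs. Planar graphs with all terminals on one face have exact flow sparsifiers of size $O(k^2)$ [GHP20]. Das, Kumar and Vaz [DKV24] gave exact flow sparsifiers of size $3^{k^3}$ for quasi-bipartite graphs. Improving on [AGK14], they also reduced graphs of bounded treewidth to instances with a bounded number of terminals.

For general planar graphs, Chen and Tan [CT24b] constructed $(1+\varepsilon)$ *cut* sparsifiers of size $k\cdot\mathrm{poly}(\log k/\varepsilon)$. Their method views cuts as cycles in the planar dual, which applies neither to multicommodity flows nor to minor-free graphs. To our knowledge, no flow sparsifier of polynomial size and quality close to $1$ was known for planar graphs.

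**Our Results.** Fix $h$. For $K_h$-minor-free graphs with arbitrary capacities we prove:

1. A flow sparsifier of quality $1+\varepsilon$ and size $f(\varepsilon)\cdot k^3\log^4k$ (Theorem 3.1).
2. A cut sparsifier of quality $1+\varepsilon$ and size $f(\varepsilon)\cdot k^2\log^4k$ (Theorem 3.2).
3. A reduction from $k$ terminals to $O(\varepsilon^{-3})$ terminals, for both flows and cuts (Theorem 3.3).

The first result covers planar graphs and graphs of bounded genus. The second extends polynomial-size $(1+\varepsilon)$ cut sparsification to all minor-free graphs; for planar graphs the bound of [CT24b] is smaller. The third extends the treewidth reductions of [AGK14, DKV24] to classes of unbounded treewidth, at the price of a factor $1+\varepsilon$ and a larger polynomial.

These are existence results, and we make no claim about running time. The function $f$ is doubly exponential in $\mathrm{poly}(1/\varepsilon)$. The sparsifiers are not contractions and need not be minor-free. We leave open whether the size can be near-linear in $k$, or polynomial in $1/\varepsilon$.

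Lemmas carrying a star (\*) are proved in the appendix.

**Techniques.** We would like to divide and conquer on the terminals, but a balanced cut may contain any number of edges. We therefore reroute the cut edges through a few *portals*, which become terminals of both sides.

Given edge lengths, we choose the portals so that any ball that stays well away from them holds little volume and few terminals. We then split the graph into cells whose diameter is proportional to their distance from the portals, and separate the graph of cells. With $O(q^2)$ portals, the detours cost only an $O(1/q)$ fraction of the total volume. Recursing gives $O(k)$ pieces with $O(\varepsilon^{-3})$ terminals each, and every piece is still minor-free.

This decomposition is cheap for only one length function. By convexity, some mixture of such decompositions overloads no edge by more than a factor $1+O(\varepsilon)$. The mixture may have many terms, but each term defines a norm in dimension $\binom k2$, so few terms need to be kept.

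It remains to sparsify the pieces. For this we need a size bound that depends only on $\varepsilon$ and the number of terminals. We know of no published bound of this kind, so Section 4 proves one.

Several ingredients come from earlier work.

- Portals are familiar from approximation schemes [Aro98]. The closest use is in the $(1+\varepsilon)$ stochastic embeddings of minor-free metrics into polylogarithmic treewidth [CLPP23, CCC+25]. Those bounds depend on the size of the graph, which ours must not.
- Our portals form a density net in the sense of [CDG06], and our cells resemble the partitions of [CKR04, LN05].
- The passage from lengths to capacities is due to Räcke [Räc08]; see also [AF09, EGK+14].
- The sampling step is the theorem of [JLLS23].
- Section 4 combines the discretization idea of [AGK14] with the smoothing behind Bourgain's almost extension theorem [Bou87, Beg99].

## 2 Preliminaries

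A *network* $G=(V,E,c)$ is an undirected multigraph with capacities $c\ge0$ and a set $K\subseteq V$ of $k$ terminals. Its *size* is its number of vertices, and $aG$ denotes $G$ with capacities multiplied by $a$. The union $G_1\uplus\dots\uplus G_r$ identifies terminals of the same name and keeps all other vertices, and all edges, disjoint.

For lengths $\ell\colon E\to\mathbb R_{\ge0}$, we write $\mathrm{dist}$ for the shortest-path distance and $B(x,r)$ for a closed ball. The *volume* is $\langle c,\ell\rangle=\sum_e c_e\ell_e$. Diameters of vertex sets are measured in the whole graph.

**Cut sparsifiers.** For $A\subseteq K$, let $\kappa_G(A)$ be the minimum capacity of a cut separating $A$ from $K\setminus A$. A network $H$ on the same terminals is a quality-$q$ cut sparsifier if $\kappa_G\le\kappa_H\le q\,\kappa_G$.

**Flow sparsifiers.** Let $\mathcal D(G)\subseteq\mathbb R_{\ge0}^{\binom K2}$ be the set of demands that can be routed fractionally in $G$. Write $G\preceq H$ if $\mathcal D(G)\subseteq\mathcal D(H)$. We call $H$ a quality-$q$ flow sparsifier if $G\preceq H\preceq qG$.

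For $x\in\mathbb R_{\ge0}^{\binom K2}$, linear programming duality gives
$$
\Phi_G(x):=\max_{\mathbf d\in\mathcal D(G)}\langle \mathbf d,x\rangle=\min\{\langle c,\ell\rangle:\ \mathrm{dist}_\ell(s,t)\ge x_{st}\text{ for all distinct }s,t\in K\}.
$$
The function $\Phi_G$ is monotone, positively homogeneous and subadditive.

### 2.1 Basic Tools

**Lemma 2.1 (\*).**

1. $G\preceq H$ if and only if $\Phi_G(d)\le\Phi_H(d)$ for every pseudometric $d$ on $K$.
2. If $G=\biguplus_iG_i$, then $\Phi_G(d)=\sum_i\Phi_{G_i}(d)$ for every pseudometric $d$, and $\kappa_G=\sum_i\kappa_{G_i}$. Each summand is restricted to its own terminals.
3. A flow sparsifier is a cut sparsifier of the same quality.
4. Suppose a map $V(G)\to V(H)$ fixes the terminals, and each edge $e$ of $G$ is assigned a walk between the images of its ends. If sending $c_e$ units along each of these walks respects the capacities of $H$, then $G\preceq H$.

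By the first two items, replacing every part of a union by a quality-$q$ sparsifier gives a quality-$q$ sparsifier of the union. This remains true if some terminals are afterwards declared non-terminals.

We use three published theorems.

**Theorem 2.2 (Klein, Plotkin and Rao [KPR93]).** For every $h$ there is $\beta$ with the following property. For every $K_h$-minor-free graph with capacities $c$ and lengths $\ell$, and every $\delta>0$, the vertices can be partitioned into sets of diameter at most $\delta$ so that the edges between different sets have total capacity at most $\beta\langle c,\ell\rangle/\delta$.

We may assume that each set induces a connected subgraph, since splitting it into components cuts no further edges.

**Theorem 2.3 (Demaine, Hajiaghayi and Kawarabayashi [DHK05]).** For every $h$ there is $\alpha$ with the following property. For every integer $q\ge1$, the edges of a $K_h$-minor-free graph can be partitioned into $q+1$ classes so that deleting any one class leaves treewidth at most $\alpha q$.

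For planar graphs this is Baker's layering [Bak94]. Recall also that a vertex-weighted graph of treewidth $t$ has a set of at most $t+1$ vertices whose removal leaves components of at most half the total weight.

**Theorem 2.4 (Jambulapati, Lee, Liu and Sidford [JLLS23]).** Let $N_1,\dots,N_m$ be norms on $\mathbb R^n$, where $n\ge2$, and let $0<\varepsilon<1$. There are weights $a_i\ge0$, of which $O(\varepsilon^{-2}n\log(n/\varepsilon)\log^{2.5}n)$ are nonzero, such that
$$
(1-\varepsilon)\sum_iN_i\le\sum_ia_iN_i\le(1+\varepsilon)\sum_iN_i .
$$

## 3 Sparsifiers for Minor-Free Graphs

This section contains our main results. Throughout, $h$ is fixed and implicit constants may depend on it.

**Theorem 3.1.** Let $0<\varepsilon\le1$. Every $K_h$-minor-free network with $k\ge2$ terminals has a flow sparsifier of quality $1+\varepsilon$ with at most
$$2^{2^{O(\varepsilon^{-10})}}\cdot k^3\log^4k$$
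vertices and edges.

**Theorem 3.2.** Let $0<\varepsilon\le1$. Every $K_h$-minor-free network with $k\ge2$ terminals has a cut sparsifier of quality $1+\varepsilon$ with at most $2^{2^{O(\varepsilon^{-3})}}\cdot k^2\log^4k$ vertices and edges.

Both follow from a reduction to few terminals.

**Theorem 3.3.** For $0<\varepsilon\le1/10$ there is $w=O(\varepsilon^{-3})$ with the following property. Suppose every $K_h$-minor-free network with at most $w$ terminals has a quality-$g$ flow sparsifier of size at most $S$. Then every $K_h$-minor-free network with $k\ge2$ terminals has a flow sparsifier of quality $(1+5\varepsilon)g$ that is a union of $O(\varepsilon^{-3}k^3\log^4k)$ networks of size at most $S$.

The same holds for cut sparsifiers, with $k^2$ in place of $k^3$.

*Proof of Theorems 3.1 and 3.2.* Apply Theorem 3.3 with $\varepsilon/10$. For flows, Theorem 4.1 provides $g=1+\varepsilon/10$ and $S=\exp\big((w/\varepsilon)^{O(w^3)}\big)=2^{2^{O(\varepsilon^{-10})}}$. For cuts, [HKNR98] provides $g=1$ and $S=2^{2^w}$. After merging parallel edges, each small network has at most $S^2$ edges. ∎

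We now prove Theorem 3.3. Deleting edges of capacity zero and treating components separately, we may assume that the input is connected and has positive capacities. The networks constructed along the way may have zero capacities.

### 3.1 Separators with Portals

For an edge $e=uv$ and a nonempty set $P$, put $\mathrm{dist}(e,P)=\min\{\mathrm{dist}(u,P),\mathrm{dist}(v,P)\}$.

**Theorem 3.4.** There is a constant $\gamma=\gamma(h)\ge1$ with the following property. Let $(V,E)$ be connected and $K_h$-minor-free, with capacities $c\ge0$, lengths $\ell>0$ and $k\ge2$ terminals. For every integer $q\ge1$ there are a nonempty set $P\subseteq V$ with $|P|\le4q^2$, and a partition $V=V_1\cup V_2$ with at most $2k/3$ terminals on each side, such that
$$
\sum_{e\in E(V_1,V_2)}c_e\,\mathrm{dist}(e,P)\le\frac{\gamma}{q}\,\langle c,\ell\rangle .
$$

*Proof.* Let $\nu=\langle c,\ell\rangle$. If $\nu=0$, all capacities vanish and the claim is trivial, so assume $\nu>0$.

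**Portals.** Define a measure of total mass $2$ on $V$ by
$$
\mu(v)=\frac{|\{v\}\cap K|}{k}+\frac1{2\nu}\sum_{e\ni v}c_e\ell_e ,
$$
and put $\tau=1/(2q^2)$. Let $r(x)$ be the least radius with $\mu(B(x,r(x)))\ge\tau$. Scan the vertices in nondecreasing order of $r$, and add $x$ to $P$ if $B(x,r(x))$ is disjoint from the balls of all vertices added before. Then $1\le|P|\le2/\tau=4q^2$.

Write $\Delta(x)=\mathrm{dist}(x,P)$. The ball of $x$ meets the ball of some $p\in P$ with $r(p)\le r(x)$, so $\Delta(x)\le2r(x)$. Hence
$$
\mu\big(B(x,\Delta(x)/3)\big)<\tau\qquad\text{for all }x\notin P. \tag{1}
$$
Call $c_e\,\mathrm{dist}(e,P)$ the *weight* of $e$. Edges incident to $P$ have weight zero. We must find a balanced cut of weight $O(\nu/q)$.

**Cells.** Choose $U$ uniformly in $[0,1)$, and divide $V\setminus P$ into the zones
$$
Z_j=\{x:2^{j+U}\le\Delta(x)<2^{j+1+U}\},\qquad j\in\mathbb Z .
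$$
An edge $e=uv$ with $0<\Delta(u)\le\Delta(v)$ joins different zones with probability at most
$$
\log_2\frac{\Delta(v)}{\Delta(u)}\le\frac{\ell_e}{\Delta(u)\ln2}.
$$
Its weight is $c_e\Delta(u)$. We can therefore fix $U$ so that the edges between zones have total weight at most $2\nu$.

Consider a zone $Z=Z_j$. Let $a=2^{j+U}$, and let $\nu_Z$ be the volume of the edges inside $Z$. Apply Theorem 2.2 to the subgraph induced by $Z$, with $\delta=a/6$, and call the resulting connected sets *cells*. The edges between these cells have capacity at most $6\beta\nu_Z/a$. Since $\Delta<2a$ on $Z$, they have weight at most $12\beta\nu_Z$.

Thus the edges between all cells have total weight at most $(12\beta+2)\nu$. Moreover, every cell $C$ satisfies
$$
C\subseteq B(x,\Delta(x)/6)\qquad\text{for all }x\in C. \tag{2}
$$

**Separating the cells.** Delete $P$, contract every cell and merge parallel edges, adding their weights. The result is a minor of $(V,E)$. Apply Theorem 2.3 to it and delete the lightest class, whose weight is at most $(12\beta+2)\nu/q$.

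The remaining graph has treewidth at most $\alpha q$. So there is a set $\mathcal C$ of at most $\alpha q+1$ cells whose removal leaves components containing at most $k/2$ terminals each.

**Cutting out the separator.** The boundary of a cell of $\mathcal C$ may be heavy, so we enlarge each such cell to a ball. For $C\in\mathcal C$, pick $x\in C$ and choose $\rho$ uniformly in $[\Delta(x)/6,\Delta(x)/3]$. By (2), the ball $B_C=B(x,\rho)$ contains $C$. It avoids $P$, and by (1) it contains fewer than $\tau k\le k/2$ terminals.

An edge $e$ can leave $B_C$ only if it has an end in $B(x,\Delta(x)/3)$. Such an edge has weight at most $\frac43c_e\Delta(x)$, and it leaves $B_C$ with probability at most $6\ell_e/\Delta(x)$. By (1), these edges have total volume at most $2\nu\tau=\nu/q^2$. We can therefore fix $\rho$ so that the edges leaving $B_C$ have weight at most $8\nu/q^2$.

**The partition.** Order the balls $B_C$ arbitrarily, and partition $V$ into the following parts:

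- the single vertices of $P$;
- each ball, minus the earlier balls;
- each component left after the removal of $\mathcal C$, minus all balls.

Every part has at most $k/2$ terminals. An edge between different parts is incident to $P$, or leaves a ball, or belongs to the deleted class. These edges have total weight at most
$$
\frac{(12\beta+2)\nu}{q}+\frac{8(\alpha q+1)\nu}{q^2}\le\frac{\gamma\nu}{q},\qquad\text{where }\gamma=12\beta+8\alpha+10 .
$$
If some part has at least $k/3$ terminals, take it as $V_1$. Otherwise, add parts to $V_1$ until it first has at least $k/3$ terminals. In both cases, $V_1$ and its complement have at most $2k/3$ terminals each. ∎

### 3.2 Splitting into Pieces

Fix the input $G=(V,E,c)$ with terminals $K$, and set $w=\lceil(600\gamma/\varepsilon)^3\rceil$.

A *piece* is a network on its own copy of $(V,E)$, with capacities $c_j\ge0$ and a nonempty terminal set $K_j\subseteq V$. In particular, every piece is $K_h$-minor-free. A *splitting* of $G$ is a finite union $G'=\biguplus_jG_j$ of pieces such that $K\subseteq\bigcup_jK_j$ and $G\preceq G'$ with respect to $K$. Its *load* is the vector $\sum_jc_j\in\mathbb R^E$.

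We call a splitting *small* if it has at most $2k$ pieces, each with at most $w$ terminals.

**Lemma 3.5.** For all lengths $\ell>0$ there is a small splitting whose load $\bar c$ satisfies $\langle\bar c,\ell\rangle\le(1+\varepsilon)\langle c,\ell\rangle$.

*Proof.* We first split one piece in two. Let it have capacities $c'$ and terminal set $K'$, where $m=|K'|>w$. Apply Theorem 3.4 with $q=\lceil m^{1/3}\rceil$ to obtain $V_1$, $V_2$ and $P$, where $|P|\le16m^{2/3}$.

For $i=1,2$, the new piece $G_i$ has terminals $(K'\cap V_i)\cup P$. It receives capacity $c'_e$ on every edge $e$ inside $V_i$. Now let $e=uv$ be a cut edge, named so that $\mathrm{dist}(u,P)\le\mathrm{dist}(v,P)$, and let $Q_e$ be a shortest path from $u$ to $P$. Add capacity $c'_e$ along $Q_e$ in *both* pieces. Also add capacity $c'_e$ on $e$ in the piece whose side contains $v$.

Map each vertex of $V_i$ to its copy in $G_i$. Route the cut edge $e$ along $Q_e$ in the piece of $u$, back along $Q_e$ in the other piece, and then along $e$. This is a walk, because the end of $Q_e$ is a common terminal. By Lemma 2.1(4), $G_1\uplus G_2$ routes every demand on $K'$ that the old piece routes.

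The split has the following effects.

- The volume grows by $2\sum_{e\in E(V_1,V_2)}c'_e\,\mathrm{dist}(e,P)$, hence by a factor of at most $1+2\gamma m^{-1/3}$.
- The new pieces together have at most $m+2|P|\le m(1+32m^{-1/3})$ terminals.
- Each new piece has at most $2m/3+16m^{2/3}\le3m/4$ terminals.

Starting from $G$, split pieces in this way, always with the same lengths $\ell$, until each has at most $w$ terminals. By Lemma 2.1(1) and (2), each step leaves a splitting of $G$. A new portal may have the same name as a terminal of another piece and be identified with it, but identifying vertices only helps routing.

Along any branch of the recursion, the terminal counts $m_1,m_2,\dots$ of the split pieces exceed $w$ and shrink by a factor of at least $4/3$ at each step. Hence
$$
\sum_im_i^{-1/3}\le\frac{w^{-1/3}}{1-(3/4)^{1/3}}\le11\,w^{-1/3}.
$$
The total volume therefore grows by a factor of at most $\exp(22\gamma w^{-1/3})\le1+\varepsilon$. The final pieces have at most $k\exp(352w^{-1/3})\le2k$ terminals in total. Each has at least one terminal, so there are at most $2k$ pieces. ∎

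### 3.3 Averaging and Sampling

We next remove the dependence on the length function.

**Lemma 3.6.** There are small splittings $G'_1,\dots,G'_M$ and weights $\theta_i>0$ summing to $1$ such that $H_0=\biguplus_i\theta_iG'_i$, glued along $K$ only, is a flow sparsifier of $G$ of quality $1+2\varepsilon$.

*Proof.* Let $\mathcal A$ be the set of loads of small splittings. We claim that $(1+2\varepsilon)c$ lies in the convex set $\mathrm{conv}(\mathcal A)+\mathbb R_{\ge0}^E$.

If not, separation gives a nonzero $\ell\ge0$ with $\langle\bar c,\ell\rangle\ge(1+2\varepsilon)\langle c,\ell\rangle$ for all $\bar c\in\mathcal A$. Here $\langle c,\ell\rangle>0$, because $c>0$. Lemma 3.5, applied to $\ell+\delta\mathbf 1$, gives $\bar c\in\mathcal A$ with
$$
\langle\bar c,\ell\rangle\le(1+\varepsilon)\langle c,\ell+\delta\mathbf 1\rangle .
$$
For small $\delta>0$ this is a contradiction.

So there are small splittings $G'_i$ whose loads satisfy $\sum_i\theta_i\bar c_i\le(1+2\varepsilon)c$. Mapping every copy of a vertex or edge to its original shows that $H_0\preceq(1+2\varepsilon)G$. Conversely, for every pseudometric $d$ on $K$,
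$$
\Phi_{H_0}(d)=\sum_i\theta_i\Phi_{G'_i}(d)\ge\Phi_G(d),
$$
so $G\preceq H_0$. ∎

*Proof of Theorem 3.3.* If $k\le w$, the hypothesis applies directly. Otherwise take the splittings of Lemma 3.6.

**Flow sparsifiers.** Define $N_i(x)=\theta_i\Phi_{G'_i}(|x|)$ on $\mathbb R^{\binom K2}$, where $|x|$ is taken coordinatewise. This is a maximum of seminorms. It is a norm because $G$ is connected and $G\preceq G'_i$.

Theorem 2.4 gives weights $a_i$, of which $O(\varepsilon^{-3}k^2\log^4k)$ are nonzero. Let
$$
H_1=\biguplus_{i:\,a_i>0}\frac{a_i\theta_i}{1-\varepsilon}\,G'_i .
$$
By Lemma 2.1(2), we have $\Phi_{H_0}\le\Phi_{H_1}\le\frac{1+\varepsilon}{1-\varepsilon}\Phi_{H_0}$ on pseudometrics. Thus $H_1$ is a flow sparsifier of $G$ of quality
$$
(1+2\varepsilon)\,\frac{1+\varepsilon}{1-\varepsilon}\le1+5\varepsilon .
$$
Each surviving splitting is a union of at most $2k$ pieces, and each piece is $K_h$-minor-free with at most $w$ terminals. Replacing every piece by a quality-$g$ sparsifier of size at most $S$ completes the construction.

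**Cut sparsifiers.** By Lemma 2.1(3), $H_0$ is also a cut sparsifier of quality $1+2\varepsilon$. Fix $t_0\in K$. For $y\in\mathbb R^K$ with $y_{t_0}=0$, let $N_i(y)$ be the minimum, over all extensions of $y$ to the vertices of $\theta_iG'_i$, of the capacity-weighted sum of $|y_u-y_v|$ over its edges $uv$.

This is a norm in dimension $k-1$. Rounding at a random threshold shows that $N_i(\mathbf 1_A)=\theta_i\kappa_{G'_i}(A)$ for all $A\subseteq K\setminus\{t_0\}$. Theorem 2.4 now keeps only $O(\varepsilon^{-3}k\log^4k)$ splittings, and the rest of the argument is unchanged. ∎

## 4 Sparsifiers for Few Terminals

We now supply the bound used for the pieces. It does not require an excluded minor.

**Theorem 4.1.** Let $0<\varepsilon\le1$. Every network with $k\ge2$ terminals has a flow sparsifier of quality $1+\varepsilon$ and size $\exp\big((k/\varepsilon)^{O(k^3)}\big)$.

Let $\lambda(s,t)$ be the maximum flow value between terminals $s$ and $t$. We first treat the case where these values are comparable.

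### 4.1 Comparable Connectivities

**Lemma 4.2.** Let $0<\eta\le1$, and suppose that $1\le\lambda(s,t)\le R$ for all distinct terminals $s,t$. Then $G$ has a flow sparsifier of quality $1+2\eta$ and size $\exp\big((kR/\eta)^{O(k^2)}\big)$.

The proof embeds $G$ in a space of bounded dimension. It then replaces each vertex by a probability distribution on a grid, rather than by a single grid point as a contraction would.

*Proof.*

**Test vectors.** For every $x\ge0$ we have $\|x\|_\infty\le\Phi_G(x)\le k^2R\|x\|_\infty$. Put $J=\lceil k^2R/\eta\rceil$. Let $\mathcal B$ be the set of vectors in $[0,1]^{\binom K2}$ whose entries are multiples of $1/J$.

It suffices to construct $H$ such that
$$
G\preceq H\qquad\text{and}\qquad\Phi_H(b)\le\Phi_G(b)+\eta\quad\text{for all }b\in\mathcal B. \tag{3}
$$
Indeed, given $x\ge0$ with $\|x\|_\infty=1$, round it up to $b\in\mathcal B$. Then
$$
\Phi_H(x)\le\Phi_H(b)\le\Phi_G(x)+k^2R/J+\eta\le(1+2\eta)\Phi_G(x).
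$$

For each $b\in\mathcal B$, choose lengths $\ell_b$ attaining $\Phi_G(b)$. Put $n=k|\mathcal B|$, and define $\phi\colon V\to[0,1]^n$ by
$$
\phi(v)_{b,t}=\min\{1,\mathrm{dist}_{\ell_b}(v,t)\}\qquad(b\in\mathcal B,\ t\in K).
$$
Write $\|z\|_b=\max_t|z_{b,t}|$. Orient each edge $e=uv$ arbitrarily and let $z_e=\phi(v)-\phi(u)$. Then
$$
\|\phi(s)-\phi(t)\|_b\ge b_{st},\qquad\sum_ec_e\|z_e\|_b\le\Phi_G(b),\qquad\sum_ec_e\|z_e\|_1\le A:=nk^2R. \tag{4}
$$

**Smoothing.** Put $\rho=1/\lceil6nA/\eta\rceil$ and $\delta=\rho^3$, so that $\rho$ is a multiple of $\delta$. Let $\Gamma=\delta\mathbb Z^n\cap[-1,2]^n$, and let $\lfloor\cdot\rfloor$ round each coordinate down to a multiple of $\delta$. Let $\xi$ be uniform in $[0,\rho)^n$, and let $\pi_y$ be the distribution of $\lfloor y+\xi\rfloor$.

The *$b$-cost* of a flow on the complete graph on $\Gamma$ is the sum, over its edges $pp'$, of the absolute flow value times $\|p-p'\|_b$.

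**Claim 4.3.** If $y$ and $y+z$ lie in $[0,1]^n$, there is a single flow carrying $\pi_y$ to $\pi_{y+z}$ whose $b$-cost is at most $\|z\|_b+5n\rho\|z\|_1$ for every $b\in\mathcal B$.

*Proof of the claim.* Assume $z\ne0$. Put $\sigma=\rho^2/\|z\|_1$ and $\psi(\theta)=\pi_{y+\theta z}$. The function $\psi$ is continuous and piecewise polynomial, so
$$
\psi(1)-\psi(0)=\frac1\sigma\int_0^1\big(\psi(\theta+\sigma)-\psi(\theta)\big)\,d\theta+\frac1\sigma\int_0^1\!\!\int_0^\sigma\big(\psi'(\theta)-\psi'(\theta+a)\big)\,da\,d\theta. \tag{5}
$$
We realize each term as the net inflow of a flow. All points involved stay within $[-1,2]^n$.

For the first term, send $1/\sigma$ units directly from $\lfloor y+\theta z+\xi\rfloor$ to $\lfloor y+(\theta+\sigma)z+\xi\rfloor$, and average over $\theta$ and $\xi$. The $b$-cost is at most
$$
(\sigma\|z\|_b+\delta)/\sigma=\|z\|_b+\rho\|z\|_1 .
$$

For the second term, fix a point $x$ and a coordinate $i$. Consider a random grid edge $(p,p+\delta\mathbf e_i)$, where $p_i$ is uniform in $\{\lfloor x_i\rfloor,\lfloor x_i\rfloor+\delta,\dots,\lfloor x_i\rfloor+\rho-\delta\}$ and the other coordinates are independently distributed as in $\pi_x$. Let $g_{i,x}$ be the flow that puts on each grid edge its probability divided by $\delta$.

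This flow moves mass $1/\rho$ from level $\lfloor x_i\rfloor$ to level $\lfloor x_i\rfloor+\rho$. Its net inflow is therefore $\partial\pi_x/\partial x_i$ whenever $x_i\notin\delta\mathbb Z$. Hence, for almost every $\theta$, the derivative $\psi'(\theta)$ is the net inflow of $\sum_iz_i\,g_{i,y+\theta z}$.

If $\|x-x'\|_\infty\le\rho^2$, the two distributions on grid edges differ by at most $2n(\rho^2+\delta)/\rho\le4n\rho$ in $\ell_1$, as one sees coordinate by coordinate. Grid edges have $b$-length at most $\delta$, so $g_{i,x}-g_{i,x'}$ has $b$-cost at most $4n\rho$. Since $\|az\|_\infty\le\rho^2$ for $0\le a\le\sigma$, the second term of (5) is realized at $b$-cost at most $4n\rho\|z\|_1$. ∎

**The sparsifier.** The network $H$ has vertex set $\Gamma$ together with the terminals. For each edge $e=uv$ of $G$, let $f_e$ be the flow of Claim 4.3 from $\pi_{\phi(u)}$ to $\pi_{\phi(v)}$. Give the edges on $\Gamma$ the capacities $\sum_ec_e|f_e|$. Join each terminal $t$ to each $p\in\Gamma$ with capacity $kR\,\pi_{\phi(t)}(p)$.

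Consider a feasible multicommodity flow in $G$. For each unit sent on an $s$–$t$ path, spread one unit from $s$ according to $\pi_{\phi(s)}$, add the flows $\pm f_e$ along the path, and collect $\pi_{\phi(t)}$ at $t$. This is a unit $s$–$t$ flow in $H$.

The capacities on $\Gamma$ are respected because each $e$ carries at most $c_e$. The terminal edges are respected because the total demand at a terminal is at most $kR$. So $G\preceq H$.

Now fix $b\in\mathcal B$. Place each terminal $t$ at $\phi(t)$, and give every edge of $H$ its length under $\|\cdot\|_b$. By (4), these lengths are feasible for $b$. Terminal edges of positive capacity have length at most $\rho$. By (4) and Claim 4.3,
$$
\Phi_H(b)\le\Phi_G(b)+5n\rho A+k^2R\rho\le\Phi_G(b)+6nA\rho\le\Phi_G(b)+\eta .
$$
This proves (3). Finally, $n=(kR/\eta)^{O(k^2)}$ and $|\Gamma|\le(4/\rho^3)^n$, which gives the size bound. ∎

### 4.2 Arbitrary Connectivities

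A large gap between connectivity values lets us treat the two scales separately.

**Lemma 4.4 (\*).** Let $G$ be connected with positive capacities, and let $0<\eta<1$. Let $K=K_1\cup\dots\cup K_r$ be a partition with $\lambda(s,t)\ge\Lambda$ inside each class and $\lambda(s,t)\le\lambda_0$ between classes, where $\Lambda\ge5k^3\lambda_0/\eta$. Choose $t_j\in K_j$ for each $j$.

Let $G_j$ be a copy of $G$ with terminals $K_j$. Let $G_0$ be a copy of $G$ in which each $K_j$ is identified into a single terminal $t_j$. Then $\frac1{1-\eta}(G_0\uplus G_1\uplus\dots\uplus G_r)$ is a flow sparsifier of $G$ of quality $\frac{1+\eta}{1-\eta}$.

*Proof of Theorem 4.1.* Put $\eta=\varepsilon/(6k)$, $q=\frac{1+\eta}{1-\eta}$ and $R=(5k^3/\eta)^k$. Let $S=\exp\big((k/\varepsilon)^{O(k^3)}\big)$ be the size bound of Lemma 4.2 for these parameters.

We show by induction that a network with $j\le k$ terminals has a flow sparsifier of quality $q^j$ with at most $(j-1)S$ non-terminals. The case $j=1$ is trivial. We may again assume that the network is connected and has positive capacities.

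The function $\lambda$ takes at most $j-1$ distinct values [GH61]. If consecutive values always have ratio less than $5k^3/\eta$, rescale and apply Lemma 4.2, noting that $1+2\eta\le q$.

Otherwise, let $\lambda_0<\Lambda$ be consecutive values with ratio at least $5k^3/\eta$. The relation $\lambda(s,t)\ge\Lambda$ is transitive, so it partitions the terminals into classes $K_1,\dots,K_r$, with $1<r<j$. Apply Lemma 4.4. Each of the networks $G_0,\dots,G_r$ has fewer than $j$ terminals, and
$$
(r-1)+\sum_i(|K_i|-1)=j-1 .
$$
The induction hypothesis now gives the claim. Finally, $q^k\le e^{3\eta k}\le1+\varepsilon$. ∎

## A Remaining Proofs

*Proof of Lemma 2.1.*

(1) Demand sets are compact, convex and closed downwards in the nonnegative orthant. So $G\preceq H$ if and only if $\Phi_G(x)\le\Phi_H(x)$ for all $x\ge0$.

Suppose the inequality holds for pseudometrics. Given $x$, let $\ell$ attain $\Phi_H(x)$, and put $d=\min\{\mathrm{dist}_\ell,\|x\|_\infty\}$ on $K$. This is a pseudometric with $d\ge x$, and $\ell$ is feasible for it. Hence
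$$
\Phi_G(x)\le\Phi_G(d)\le\Phi_H(d)\le\Phi_H(x).
$$

(2) A path between terminals of $G$ breaks into paths between terminals of individual parts. By the triangle inequality, lengths on $G$ are feasible for $d$ exactly when their restrictions to all parts are feasible. For cuts, once the sides of the terminals are fixed, the non-terminals of different parts can be placed independently.

(3) Let $d_A$ equal $1$ on the pairs separated by $A$, and $0$ on the other pairs. Then $\Phi_G(d_A)$ is the maximum flow between $A$ and $K\setminus A$, which equals $\kappa_G(A)$.

(4) Replace each edge of each flow path by its assigned walk. ∎

*Proof of Lemma 4.4.* Put $G^*=G_0\uplus\dots\uplus G_r$. By Lemma 2.1(1), it suffices to show that $|\Phi_{G^*}(d)-\Phi_G(d)|\le\eta\,\Phi_G(d)$ for every pseudometric $d$.

Take a minimum $t_i$–$t_j$ cut for each pair $i<j$, and let $F$ be the union of their edge sets. Then $c(F)\le k^2\lambda_0$. None of these cuts splits a class, because $\lambda_0<\Lambda$. So in the common refinement of the cuts, the classes $K_j$ lie in distinct blocks $V_j$, and $F$ is the set of edges between different blocks.

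Let $D$ be the largest $d$-diameter of a class. Routing $\Lambda$ units between a pair attaining it gives $\Phi_G(d)\ge\Lambda D$. Consequently,
$$
5kD\,c(F)\le\eta\,\Phi_G(d). \tag{6}
$$

**Bounding $\Phi_G$.** Let $\ell_0,\dots,\ell_r$ be optimal lengths for $G_0,\dots,G_r$, regarded as lengths on $E$. Put
$$
\ell=\ell_0+\dots+\ell_r+2D\,\mathbf 1_F .
$$
Pairs inside $K_j$ are kept far enough apart by $\ell_j$. A path from $s\in K_i$ to $t\in K_j$, with $i\ne j$, uses an edge of $F$ and has $\ell_0$-length at least $d(t_i,t_j)\ge d(s,t)-2D$. Thus $\ell$ is feasible for $d$, and
$$
\Phi_G(d)\le\Phi_{G^*}(d)+2D\,c(F).
$$

**Bounding $\Phi_{G^*}$.** Let $\ell$ attain $\Phi_G(d)$. Replacing $d$ by $\mathrm{dist}_\ell$ leaves $\Phi_G(d)$ unchanged and cannot decrease $\Phi_{G^*}(d)$. We may therefore assume that $d=\mathrm{dist}_\ell$ on $K$, with $D$ defined for this $d$.

View each edge as a segment of length $\ell_e$. Let $B_j$ be the set of points of $G[V_j]$ at distance at most $2D$ from $t_j$, with distance measured in $G$. These sets are disjoint, and $K_j\subseteq B_j$. Let $\ell'_j(e)$ be the length of $e\cap B_j$, and put $\ell'_0=\ell-\sum_{j\ge1}\ell'_j$.

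For $j\ge1$, the lengths $\ell'_j+D\,\mathbf 1_F$ are feasible for $G_j$. To see this, consider a path between $s,t\in K_j$.

- If it uses $F$, its length is at least $D\ge d(s,t)$.
- If it stays in $B_j$, it keeps its full $\ell$-length.
- Otherwise, it travels at least $2D-d(s,t_j)\ge D$ inside $B_j$ before leaving.

The lengths $\ell'_0+4kD\,\mathbf 1_F$ are feasible for $G_0$. A $t_i$–$t_j$ path in $G_0$, with $i\ne j$, is a sequence of paths in $G$ with jumps inside classes. Follow it from $t_i$. Whenever it reaches a set $B_l$, move directly to its last point in $B_l$, at a cost of at most $4D$ in $\ell$-length. This happens at most once for each $l$ and removes all jumps.

Hence $d(t_i,t_j)$ is at most the $\ell'_0$-length of the path plus $4kD$. The path uses an edge of $F$, which supplies the additional $4kD$.

Adding the volumes gives $\Phi_{G^*}(d)\le\Phi_G(d)+5kD\,c(F)$. Together with (6), the two bounds prove the lemma. ∎
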